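\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[plainpages=false]{hyperref}

\numberwithin{equation}{section}

\newcommand{\Om}{\Omega}
\newcommand{\pom}{{\partial\Omega}}
\newcommand{\bom}{{\overline\Omega}}
\newcommand{\e}{\epsilon}
\newcommand{\dist}{\operatorname{dist}}

\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{rem}[prop]{Remark}

\begin{document}
\baselineskip=16.4pt
\parskip=3pt

\title[H\"older regularity for the complex Monge-Amp\`ere equation]
{A short proof of H\"older regularity for the complex Monge-Amp\`ere Dirichlet problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof of the theorem of Hu and Zhou on the global H\"older continuity of solutions to the complex Monge-Amp\`ere equation with $L^p$ density and $C^\alpha$ boundary data, on a strictly pseudo-convex domain in a Hermitian manifold. The proof uses neither a stability estimate nor a smoothing of the solution. In dimension $n\geq2$ it gives every exponent $\theta\leq\frac{\alpha}{2}$ with $\theta<\frac{2(p-1)}{np}$, which improves the original range.
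\end{abstract}

\subjclass[2020]{Primary: 32W20; Secondary: 35J60.}

\maketitle

\section{Introduction}

Let $(X,\omega)$ be a Hermitian manifold of dimension $n$, and let $\Om\Subset X$ be a smooth strictly pseudo-convex open set. As in \cite{GGZ}, and as in the proof in \cite[\S4.2]{HZ1}, this means that $\Om=\{\rho<0\}$ for a smooth defining function $\rho$ with $dd^c\rho\geq\omega$ on a neighborhood of $\bom$. Given $0\leq f\in L^p(\Om,\omega^n)$ with $p>1$ and $\varphi\in C(\pom)$, we are concerned with the solution $u\in PSH(\Om)\cap C(\bom)$ of
\begin{equation}\label{CMA}
\left\{
\begin{alignedat}{2}
(dd^cu)^n&=f\omega^n\quad&&\text{in }\Om,\\
u&=\varphi&&\text{on }\pom.
\end{alignedat}
\right.
\end{equation}
We write
\[p^*=\frac{p}{p-1},\qquad \gamma_0=\frac1{p^*+1},\qquad \gamma_n=\frac1{np^*+1}.\]

In $\mathbb C^n$, the problem was solved by Bedford-Taylor \cite{BT1} for continuous $f$ and by Ko\l odziej \cite{K1,K2} for $f\in L^p$. H\"older estimates for $L^p$ densities go back to Guedj-Ko\l odziej-Zeriahi \cite{GKZ}. Their work, completed by Charabati \cite{Ch1}, gives all exponents below $2\gamma_n$ when $\varphi\in C^{1,1}$. For $\varphi\in C^\alpha$, Charabati \cite{Ch2}, building on \cite{BKPZ}, reached $\min\{\frac\alpha2,\gamma\}$ for $\gamma<\gamma_n$; see \cite{G} for Stein spaces. Hu and Zhou \cite[Theorem 1.1]{HZ1} then proved, on complete Hermitian manifolds, a global estimate with exponent
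\begin{equation}\label{HZ}
\alpha'=\min\{\beta,(1+\beta)\gamma\},\quad
\beta=\max\Big\{\min\Big\{\gamma'',\frac{\alpha}{2+\alpha}\Big\},\min\Big\{\frac\alpha2,\gamma'\Big\}\Big\},
\end{equation}
for any $0<\gamma,\gamma'<\gamma_n$ and $0<\gamma''<\gamma_0$. Their proof follows the scheme of \cite{GKZ} and consists of:
\begin{enumerate}
\item two barrier constructions, one for each term in $\beta$;
\item an $L^1$ bound for the difference between $u$ and its regularization;
\item the stability estimate, which turns an $L^1$ bound into a uniform one;
\item on manifolds, the Hessian estimate for Demailly's regularization and the Kiselman-Legendre transform \cite{D,BD}, which restore plurisubharmonicity;
\item a lemma recovering H\"older continuity from the rate of regularization.
\end{enumerate}

In this paper we use one barrier, and we replace (2)--(4) by one comparison argument. In $\mathbb C^n$ the idea is as follows. For a unit vector $e$, consider
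\[W(z)=\max_{0\leq s\leq2\e}\{u(z+se)-h(s)\},\]
where $h$ is a \emph{concave} quadratic with $h''=-2\e^{\theta-2}$. Where the maximum is attained inside the interval, a reflection shows that $dd^cW$ has an eigenvalue at least $\e^{\theta-2}$. There the Monge-Amp\`ere density of $W+\e^\theta\rho$ is at least $\e^{n\theta-2}$. The part of $f$ above this level has a potential of size $O(\e^\theta)$, so the comparison principle gives $W\leq u+C\e^\theta$. On a manifold the same argument applies, with flows of holomorphic vector fields in place of translations. It proves the following theorem.

\begin{theo}\label{main}
Let $\Om$ be a relatively compact smooth strictly pseudo-convex open subset of a Hermitian manifold $(X,\omega)$. Let $u$ solve \eqref{CMA}, where $0\leq f\in L^p(\Om,\omega^n)$, $p>1$, and $\varphi\in C^\alpha(\pom)$, $\alpha>0$. If
\begin{equation}\label{range}
0<\theta\leq\frac\alpha2\qquad\text{and}\qquad\theta<\min\Big\{\frac1{p^*},\frac2{np^*}\Big\},
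\end{equation}
then $u\in C^\theta(\bom)$ and
\[\|u\|_{C^{0,\theta}(\bom)}\leq C.\]
For fixed $(X,\omega)$ and $\Om$, the constant $C$ depends only on $p$, $\alpha$, $\theta$, $\|\varphi\|_{C^\alpha(\pom)}$ and $\|f\|_{L^p(\Om)}$. In particular, the conclusion holds for the exponent $\theta=\alpha'$ in \eqref{HZ}.
\end{theo}

The last assertion is the theorem of Hu and Zhou. It follows from the first because
\[\alpha'\leq\beta\leq\frac\alpha2,\qquad \alpha'\leq\beta<\gamma_0<\frac1{p^*},\qquad \alpha'\leq(1+\beta)\gamma<2\gamma_n<\frac2{np^*}.\]
The results we quote are the comparison principle, Ko\l odziej's theorem in a ball, and textbook properties of Stein manifolds. The first two are also used in \cite{HZ1}, and the last are not needed in $\mathbb C^n$.

Several of the ideas come from earlier work. Comparing $u$ with its translates is the method of Walsh \cite{Wa} and Bedford-Taylor \cite{BT1}; automorphisms play this role on homogeneous manifolds in \cite{EGZ}. The use of a reflection with a concave penalty is adapted from the method of Ishii-Lions \cite{IL}, whose probabilistic counterpart is coupling by reflection \cite{LR}. On compact K\"ahler manifolds, the range $\theta<\frac2{np^*}$ was recently obtained by Hu and Zhou \cite{HZ2}. They also truncate the density, and then use a stability theorem and a second-order estimate along the twisted K\"ahler-Ricci flow. They report that McCleerey announced the same compact result in November 2026, with a proof by a two-point maximum principle. We have not seen that proof. Lemma \ref{reflection} below is also a two-point argument, and the two may well be related.

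We normalize $dd^c=i\partial\bar\partial$, and write $\omega=i\sum g_{j\bar l}\,dz_j\wedge d\bar z_l$ and $|Z|^2=\sum g_{j\bar l}Z^j\overline{Z^l}$. Constants $C$ have the dependence stated in Theorem \ref{main}. They never depend on $\e$.

\vskip 20pt

\section{H\"older continuity via holomorphic flows}

In this section we reduce the H\"older estimate to a boundary estimate and an inequality between two scales.

Restrict $\rho$ to a small neighborhood of $\bom$. For small $c>0$, the open set $Y=\{\rho<c\}\supset\bom$ has the strictly plurisubharmonic exhaustion $1/(c-\rho)$, so it is Stein by Grauert's theorem. We use two properties of Stein manifolds \cite[Chapters V and VII]{H}. The first is part of the definition, and the second is a case of Cartan's Theorem A.
\begin{enumerate}
\item[(S1)] For each $x\in Y$, some holomorphic map $Y\to\mathbb C^n$ is a coordinate system near $x$.
\item[(S2)] Each vector in $T^{1,0}Y$ is a value of a holomorphic vector field on $Y$.
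\end{enumerate}
By (S2) and compactness, there is a finite family $\mathcal Z$ of holomorphic vector fields on $Y$ that spans $T^{1,0}_xY$ at every $x\in\bom$. We arrange that $i\mathcal Z=\mathcal Z$ and that $|Z|\leq1$ on $\bom$ for all $Z\in\mathcal Z$. Let $\Phi^Z_\zeta$ be the flow of $Z$ at complex time $\zeta$. Fix $\e_0\in(0,1]$ so that each $\Phi^Z_\zeta(x)$ is defined and holomorphic in $(\zeta,x)$ near $\{|\zeta|\leq2\e_0\}\times\bom$. In $\mathbb C^n$ one takes constant fields, and the flows are translations.

For $u\in C(X)$, $Z\in\mathcal Z$ and $0\leq s\leq2\e_0$, put
\[m_Z(s)=\max_{\bom}\,(u\circ\Phi^Z_s-u)^+.\]

\begin{lem}\label{elementary}
Let $0<\theta<1$ and $u\in C(X)$. Suppose that, for some $A>0$,
\begin{enumerate}
\item $|u|\leq A$, and $|u(x)-u(y)|\leq A\dist(x,y)^\theta$ for $x\in X$, $y\in\pom$;
\item $m_Z(\e)\leq\frac12m_Z(2\e)+A\e^\theta$ for $Z\in\mathcal Z$, $0<\e\leq\e_0$.
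\end{enumerate}
Then $|u(x)-u(y)|\leq CA\dist(x,y)^\theta$ for all $x,y\in\bom$.
\end{lem}

\begin{proof}
Given $0<\e\leq\e_0$, choose $j$ with $\e_0<2^j\e\leq2\e_0$. Applying (2) $j$ times gives
\begin{equation}\label{along}
m_Z(\e)\leq2^{1-j}A+A\e^\theta\sum_{l\geq0}2^{l(\theta-1)}\leq CA\e^\theta.
\end{equation}

For $x_0\in\bom$, choose $Z_1,\dots,Z_{2n}\in\mathcal Z$ forming a real basis of $T^{1,0}_{x_0}Y$. The map
\[(x,s)\longmapsto\big(x,\ \Phi^{Z_{2n}}_{s_{2n}}\circ\dots\circ\Phi^{Z_1}_{s_1}(x)\big),\qquad s\in\mathbb R^{2n},\]
is a local diffeomorphism at $(x_0,0)$ and sends $(x,0)$ to $(x,x)$. By compactness, there is $\delta_0>0$ such that any $x,y\in\bom$ at distance $\delta<\delta_0$ are joined by a path of $2n$ flow arcs, with times $|s_j|\leq C\delta\leq\e_0$. Replacing $Z_j$ by $-Z_j$ where necessary, we have $s_j\geq0$.

If the path stays in $\bom$, then \eqref{along} gives $u(y)-u(x)\leq CA\delta^\theta$. Otherwise it meets $\pom$ within distance $C\delta$ of $x$ and $y$, and (1) gives the same bound. For $\delta\geq\delta_0$ the bound follows from $|u|\leq A$. Exchanging $x$ and $y$ finishes the proof.
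\end{proof}

\vskip 20pt

\section{Boundary H\"older continuity}

From now on $u$ and $\theta$ are as in Theorem \ref{main}; note that $\theta<1$. We need two classical results.

\begin{theo}[\cite{K1,K2}]\label{kol}
Let $B\subset\mathbb C^n$ be a ball with Lebesgue measure $\mu$, and let $r>1$. For every $0\leq g\in L^r(B)$ there is $w\in PSH(B)\cap C(\overline B)$, vanishing on $\partial B$, with
\[(dd^cw)^n=g\,d\mu,\qquad -C(n,r,B)\|g\|_{L^r(B)}^{1/n}\leq w\leq0.\]
\end{theo}

The second is the comparison principle (\cite{BT2}, \cite[Theorem 4.3]{Be}; see also \cite[\S1.2]{GGZ}). If $D\subset\Om$ is open and $v_1,v_2\in PSH(D)\cap C(\overline D)$ satisfy $(dd^cv_1)^n\geq(dd^cv_2)^n$ in $D$ and $v_1\leq v_2$ on $\partial D$, then $v_1\leq v_2$ in $D$. Recall also that every term in the binomial expansion of $(dd^cv_1+dd^cv_2)^n$ is a positive measure.

Together they show that, up to an error $O(\e^\theta)$, we may treat $f$ as bounded. This will be used both at the boundary and in the interior. Put $k=\min\{n,2\}$.

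\begin{lem}\label{truncation}
Let $0<\e\leq1$, let $D\subset\Om$ be open, and let $v\in PSH(D)\cap C(\overline D)$ satisfy
\[(dd^cv)^n\geq\e^{n\theta-k}\omega^n\ \text{ in }D,\qquad v\leq u\ \text{ on }\partial D.\]
Then $v\leq u+C\e^\theta$ in $D$, with $C$ independent of $D$ and $v$.
\end{lem}

\begin{proof}
Set $M=\e^{n\theta-k}$, $g=f\mathbf 1_{\{f>M\}}$ and $r=p(1-\frac{n\theta}k)$. The second condition in \eqref{range} says exactly that $r>1$. Since $r<p$,
\[\int_\Om g^r\omega^n\leq M^{r-p}\int_\Om f^p\omega^n=\e^{n\theta r}\int_\Om f^p\omega^n,\]
and so $\|g\|_{L^r}^{1/n}\leq C\e^\theta$.

By (S1), we can fix a finite cover of $\bom$ by open sets $U_j\Subset Y$, and holomorphic maps $F_j:Y\to\mathbb C^n$ such that $F_j$ is a coordinate system near $\overline{U_j}$. Fix a ball $B$ containing every $F_j(\bom)$. The push-forward of $\mathbf 1_{U_j\cap\Om}\,g\,\omega^n$ by $F_j$ has a density of $L^r(B)$ norm at most $C\|g\|_{L^r}$. Let $w_j$ be its potential given by Theorem \ref{kol}. Then $w=\sum_jw_j\circ F_j$ belongs to $PSH(\Om)\cap C(\bom)$, satisfies $-C\e^\theta\leq w\leq0$, and has $(dd^cw)^n\geq g\omega^n$ on each $U_j\cap\Om$. Hence
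\[(dd^c(v+w))^n\geq(M+g)\omega^n\geq f\omega^n\quad\text{in }D,\]
and the comparison principle gives $v+w\leq u$.
\end{proof}

Since $2\theta\leq\alpha$, we have $\varphi\in C^{2\theta}(\pom)$. Here $C^{2\theta}$ means $C^{0,2\theta}$ if $2\theta\leq1$ and $C^{1,2\theta-1}$ otherwise. Using a tubular neighborhood of $\pom$ and a cut-off, extend $\varphi$ to a compactly supported function on $X$ with $C^{2\theta}$ norm at most $C$. Extend $u$ continuously to $X$ by setting $u=\varphi$ outside $\Om$.

\begin{lem}\label{boundary}
We have $|u|\leq C$ on $X$, and
\[|u(x)-u(y)|\leq C\dist(x,y)^\theta\qquad\text{for }x\in X,\ y\in\pom.\]
\end{lem}

\begin{proof}
Let $0<\e\leq1$. Mollify $\varphi$ at scale $\sqrt\e$, using a partition of unity and an even kernel in each chart. This gives a smooth function $\psi$ with
\[|\psi-\varphi|\leq C_0\e^\theta,\qquad \pm dd^c\psi\leq C_0\e^{\theta-1}\omega\qquad\text{on }\bom.\]
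The functions
\[v_\pm=\pm\psi+(C_0+1)\e^{\theta-1}\rho-C_0\e^\theta\]
satisfy $dd^cv_\pm\geq\e^{\theta-1}\omega$ in $\Om$ and $v_\pm\leq\pm u$ on $\pom$. As $k\leq n$, Lemma \ref{truncation} gives $v_+\leq u+C\e^\theta$. The maximum principle gives $u+v_-\leq0$. Thus
\[|u-\varphi|\leq C(\e^\theta+\e^{\theta-1}|\rho|)\quad\text{in }\Om.\]
At $x\in\Om$, the choice $\e=|\rho(x)|/\max_\bom|\rho|$ yields
\[|u(x)-\varphi(x)|\leq C|\rho(x)|^\theta\leq C\dist(x,\pom)^\theta.\]
The lemma follows, since $\varphi$ is bounded and $\theta$-H\"older on $X$.
\end{proof}

\vskip 20pt

\section{Proof of Theorem \ref{main}}

It remains to verify condition (2) of Lemma \ref{elementary}. Fix $Z\in\mathcal Z$ and $0<\e\leq\e_0$, and write $\Phi=\Phi^Z$ and $m=m_Z$. For a polynomial $h(s)=as-bs^2$ with $a\in\mathbb R$ and $b>0$, define the continuous function
\begin{equation}\label{defW}
W(x)=\max_{0\leq s\leq2\e}\{u(\Phi_s(x))-h(s)\},\qquad x\in\bom.
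\end{equation}
We denote the arc $\{\Phi_s(x):0\leq s\leq2\e\}$ by $\Gamma_x$. The main point is that concavity of $h$ forces a lower bound on the Laplacian of $W$.

\begin{lem}\label{reflection}
Let $D\subset\Om$ be open. Suppose that for every $x\in D$ we have $\Gamma_x\subset\Om$, and that the maximum in \eqref{defW} is attained at some $s\in(0,2\e)$. Then $W\in PSH(D)$ and
\[n\,dd^cW\wedge\omega^{n-1}\geq2b\,\omega^n\quad\text{in }D.\]
\end{lem}

\begin{proof}
On $D$, the function $W$ is continuous and is a supremum of plurisubharmonic functions, so it is plurisubharmonic.

Let $x\in D$ and let $s\in(0,2\e)$ be a maximizer at $x$. For small $\zeta\in\mathbb C$, the real number $s-\zeta-\bar\zeta$ is a competitor in \eqref{defW} at the point $\Phi_\zeta(x)$. By the group law of the flow,
\[W(\Phi_\zeta(x))\geq u(\Phi_{s-\bar\zeta}(x))-h(s-\zeta-\bar\zeta),\]
with equality at $\zeta=0$. The function $\zeta\mapsto u(\Phi_{s-\bar\zeta}(x))$ is subharmonic near $0$, because the reflection $\zeta\mapsto s-\bar\zeta$ preserves subharmonicity. The mean of $-h(s-\zeta-\bar\zeta)$ over $|\zeta|=t$ is $-h(s)+2bt^2$. Therefore
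\begin{equation}\label{mean}
\frac1{2\pi}\int_0^{2\pi}W(\Phi_{te^{i\tau}}(x))\,d\tau\geq W(x)+2bt^2\qquad\text{for all small }t>0.
\end{equation}

In particular $Z$ has no zero in $D$. So near any point of $D$ there are holomorphic coordinates with $Z=\partial/\partial z_1$, and in them $\Phi_\zeta$ is translation by $\zeta$ in $z_1$. By \eqref{mean}, the continuous function $W-2b|z_1|^2$ has the local submean value property in $z_1$, so it is subharmonic in $z_1$. Hence $W_{1\bar1}\geq2b$ in the sense of distributions. The trace of a semipositive Hermitian form is at least its value on any vector of length at most one, such as $Z$. Thus
\[n\,dd^cW\wedge\omega^{n-1}=(\operatorname{tr}_\omega dd^cW)\,\omega^n\geq W_{1\bar1}\,\omega^n\geq2b\,\omega^n.\]
These inequalities hold pointwise for the mollifications of $W$ in the chart, and they pass to the weak limit.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
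In \eqref{defW} take
\[h(s)=\frac{s}{2\e}\,m(2\e)+\e^{\theta-2}s(2\e-s).\]
Then $b=\e^{\theta-2}$, $h\geq0$ on $[0,2\e]$, and
\[h(0)=0,\qquad h(\e)=\tfrac12m(2\e)+\e^\theta,\qquad h(2\e)=m(2\e).\]

Each arc $\Gamma_x$ has length at most $C\e$. If it meets $\pom$, then by Lemma \ref{boundary} the oscillation of $u$ on it is at most $C_1\e^\theta$, and so $W(x)\leq u(x)+C_1\e^\theta$. Put
\[D=\{x\in\bom:\ W(x)>u(x)+C_1\e^\theta\}.\]
Then $\Gamma_x\subset\Om$ for every $x\in D$; in particular $D$ is an open subset of $\Om$. At $s=0$ and at $s=2\e$ we have $u(\Phi_s(x))-h(s)\leq u(x)$, by the definition of $m$. So for $x\in D$ neither endpoint is a maximizer, and Lemma \ref{reflection} applies.

The function $v=W+\e^\theta\rho-C_1\e^\theta$ is therefore plurisubharmonic in $D$, and since $dd^c\rho\geq\omega$,
\[(dd^cv)^n\geq n\,\e^{(n-1)\theta}\,dd^cW\wedge\omega^{n-1}\geq2\e^{n\theta-2}\omega^n\geq\e^{n\theta-k}\omega^n\quad\text{in }D.\]
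Moreover $v\leq u$ on $\partial D$, because $\rho\leq0$ on $\bom$. Lemma \ref{truncation} gives $W\leq u+C\e^\theta$ in $D$. The same bound holds on $\bom\setminus D$ by the definition of $D$. Taking $s=\e$ in \eqref{defW}, we conclude that
\[m(\e)\leq h(\e)+C\e^\theta=\tfrac12m(2\e)+(C+1)\e^\theta.\]
This is condition (2) of Lemma \ref{elementary}. Condition (1) is Lemma \ref{boundary}, and the theorem follows.
\end{proof}

\begin{rem}
For $n\geq2$, condition \eqref{range} reads $0<\theta\leq\frac\alpha2$, $\theta<\frac2{np^*}$, and neither threshold can be raised. For the first, let $0<\alpha<2$ and take $u=-(1-\operatorname{Re}z_1)^{\alpha/2}$ on the unit ball. Then $f=0$ and $\varphi=-2^{-\alpha/2}|z-(1,0,\dots,0)|^\alpha$, while $u$ is no better than $\frac\alpha2$-H\"older. For the second, see \cite{Pl} and \cite[\S4]{GKZ}. Our argument does not decide the endpoint $\theta=\frac2{np^*}$.
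\end{rem}

\begin{thebibliography}{BKPZ}

\bibitem[BKPZ]{BKPZ}
Baracco, L., Khanh, T. V., Pinton, S., and Zampieri, G.,
H\"older regularity of the solution to the complex Monge-Amp\`ere equation with $L^p$ density,
\emph{Calc. Var. Partial Differential Equations} \textbf{55} (2016), Art.~74.

\bibitem[Be]{Be}
Bedford, E.,
The operator $(dd^c)^n$ on complex spaces,
in \emph{S\'eminaire Lelong-Skoda 1980/81}, Lecture Notes in Math. \textbf{919}, Springer, 1982, pp.~294--323.

\bibitem[BT1]{BT1}
Bedford, E. and Taylor, B. A.,
The Dirichlet problem for a complex Monge-Amp\`ere equation,
\emph{Invent. Math.} \textbf{37} (1976), 1--44.

\bibitem[BT2]{BT2}
Bedford, E. and Taylor, B. A.,
A new capacity for plurisubharmonic functions,
\emph{Acta Math.} \textbf{149} (1982), 1--40.

\bibitem[BD]{BD}
Berman, R. and Demailly, J.-P.,
Regularity of plurisubharmonic upper envelopes in big cohomology classes,
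in \emph{Perspectives in Analysis, Geometry, and Topology}, Progr. Math. \textbf{296}, Birkh\"auser, 2012, pp.~39--66.

\bibitem[Ch1]{Ch1}
Charabati, M.,
H\"older regularity for solutions to complex Monge-Amp\`ere equations,
\emph{Ann. Polon. Math.} \textbf{113} (2015), 109--127.

\bibitem[Ch2]{Ch2}
Charabati, M.,
Regularity of solutions to the Dirichlet problem for Monge-Amp\`ere equations,
\emph{Indiana Univ. Math. J.} \textbf{66} (2017), 2187--2204.

\bibitem[D]{D}
Demailly, J.-P.,
Estimations $L^2$ pour l'op\'erateur $\bar\partial$ d'un fibr\'e vectoriel holomorphe semi-positif au-dessus d'une vari\'et\'e k\"ahl\'erienne compl\`ete,
\emph{Ann. Sci. \'Ec. Norm. Sup\'er. (4)} \textbf{15} (1982), 457--511.

\bibitem[EGZ]{EGZ}
Eyssidieux, P., Guedj, V., and Zeriahi, A.,
Singular K\"ahler-Einstein metrics,
\emph{J. Amer. Math. Soc.} \textbf{22} (2009), 607--639.

\bibitem[G]{G}
Cerqueira-Gon\c calves, G.,
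Modulus of continuity of solutions to complex Monge-Amp\`ere equations on Stein spaces,
Preprint, \texttt{arXiv:2405.17242}.

\bibitem[GGZ]{GGZ}
Guedj, V., Guenancia, H., and Zeriahi, A.,
Continuity of singular K\"ahler-Einstein potentials,
\emph{Int. Math. Res. Not. IMRN} (2023), no.~2, 1355--1377.

\bibitem[GKZ]{GKZ}
Guedj, V., Ko\l odziej, S., and Zeriahi, A.,
H\"older continuous solutions to Monge-Amp\`ere equations,
\emph{Bull. Lond. Math. Soc.} \textbf{40} (2008), 1070--1080.

\bibitem[H]{H}
H\"ormander, L.,
\emph{An Introduction to Complex Analysis in Several Variables}, 3rd ed., North-Holland, 1990.

\bibitem[HZ1]{HZ1}
Hu, Y. and Zhou, B.,
H\"older regularity of Dirichlet problem for the complex Monge-Amp\`ere equation,
Preprint, \texttt{arXiv:2509.11329}.

\bibitem[HZ2]{HZ2}
Hu, Y. and Zhou, B.,
H\"older estimates for complex Monge-Amp\`ere equations with $L^p$ densities on K\"ahler manifolds,
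Preprint, \texttt{arXiv:2612.17031}.

\bibitem[IL]{IL}
Ishii, H. and Lions, P.-L.,
Viscosity solutions of fully nonlinear second-order elliptic partial differential equations,
\emph{J. Differential Equations} \textbf{83} (1990), 26--78.

\bibitem[K1]{K1}
Ko\l odziej, S.,
Some sufficient conditions for solvability of the Dirichlet problem for the complex Monge-Amp\`ere operator,
\emph{Ann. Polon. Math.} \textbf{65} (1996), 11--21.

\bibitem[K2]{K2}
Ko\l odziej, S.,
The complex Monge-Amp\`ere equation,
\emph{Acta Math.} \textbf{180} (1998), 69--117.

\bibitem[LR]{LR}
Lindvall, T. and Rogers, L. C. G.,
Coupling of multidimensional diffusions by reflection,
\emph{Ann. Probab.} \textbf{14} (1986), 860--872.

\bibitem[Pl]{Pl}
Pli\'s, S.,
A counterexample to the regularity of the degenerate complex Monge-Amp\`ere equation,
\emph{Ann. Polon. Math.} \textbf{86} (2005), 171--175.

\bibitem[Wa]{Wa}
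Walsh, J. B.,
Continuity of envelopes of plurisubharmonic functions,
\emph{J. Math. Mech.} \textbf{18} (1968/69), 143--148.

\end{thebibliography}
\end{document}
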